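\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\bfy}{\mathbf{y}}
\newcommand{\bfz}{\mathbf{z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}

\begin{document}

\title[Strichartz estimates beyond the decoupling range]
{Mixed-norm Strichartz estimates on the torus beyond the decoupling range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\geq2$, we prove the $L^s_tL^p_x$ Strichartz estimate on the square torus, with an $\eps$-loss of derivatives, for a range of admissible pairs with $p>2+4/d$. Mixed-norm decoupling is known to fail for all such pairs. For $d\geq 3$ we also lower the loss of $2/(d+2)$ derivatives in the endpoint estimate. The gain is very small in low dimensions, and it covers a quarter of the missing range as $d\to\infty$. The proof combines a Tomas--Stein argument modulo a random composite integer with bounds for bilinear forms in Gauss sums over sparse sets.
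\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

We study solutions of the free Schr\"odinger equation on $\T^d=\R^d/\Z^d$ whose initial datum $u_0$ has Fourier support in $[-N,N]^d$. After a rescaling of time, these are the exponential sums
\begin{equation}
\label{eq:wave}
u(x,t)=\sum_{\xi\in\Z^d}\wh{u}_0(\xi)\,e(\xi\cdot x+|\xi|^2t)\qquad(x\in\T^d,\ t\in\T).
\end{equation}
A pair $(s,p)\in[2,\infty]^2$ is called admissible when $\frac2s+\frac dp=\frac d2$. On $\R^d$, solutions with $L^2$ data lie in $L^s_tL^p_x$ for all admissible pairs, except $(2,\infty)$ when $d=2$; see Keel and Tao~\cite{KT}. On the torus, the examples of a single frequency and of the Dirichlet kernel lead to the conjecture that
\begin{equation}
\label{eq:conj}
\|u\|_{L^s_tL^p_x}\lesssim_\eps N^\eps\big(1+N^{\frac d2-\frac dp-\frac2s}\big)\|u_0\|_2
\end{equation}
for all $s,p\geq2$. For $d\geq2$ and a given $s$, the admissible value of $p$ implies all the others, by the inequalities of H\"older and Bernstein.

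The diagonal admissible pair is $s=p=2+\frac4d$. There \eqref{eq:conj} was proved by Bourgain~\cite{B93} for $d\leq2$, and by Bourgain and Demeter~\cite{BD} in all dimensions through $\ell^2$ decoupling. Interpolation with the conservation of mass gives \eqref{eq:conj} for all $s\geq2+\frac4d$. On the diagonal even the exact logarithmic loss is now known, by work of Herr and Kwak~\cite{HK}, of Deng, Fan, Guo, Guo and Luo~\cite{DFGGL}, and of Wei~\cite{Wei}.

The other side of the diagonal behaves differently. Dasu, Jung, Li and Madrid~\cite{DJLM} determined the mixed-norm decoupling exponents of the paraboloid, and found that decoupling loses a power whenever $p>2+\frac4d$, whatever the value of $s$. They left open whether the periodic estimate survives in that region. As far as we know, \eqref{eq:conj} has not been established for any admissible pair with $p>2+\frac4d$, in any dimension. We show that it does extend past the diagonal as soon as $d\geq2$. Throughout the article we let
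\begin{equation}
\label{eq:kappa}
\kappa_d=10^{-8}\quad(2\leq d\leq9),\qquad\qquad\kappa_d=\frac{d-9}{2d+5}\quad(d\geq10).
\end{equation}

\begin{theorem}
\label{thm:main}
Let $d\geq2$. The estimate \eqref{eq:conj} holds for all $s\geq\frac{2(d+2-\kappa_d)}{d}$ and all $p\geq2$. In particular, $\|u\|_{L^s_tL^p_x}\lesssim_\eps N^\eps\|u_0\|_2$ for every admissible pair with
\[
2\leq p\leq2+\frac4{d-\kappa_d}.
\]
\end{theorem}

In this notation the theorem of Bourgain and Demeter corresponds to the value $0$ of $\kappa_d$, and the full conjecture to the value $2$. We do not prove the full conjecture: our exponent tends to $\frac12$ as $d\to\infty$.

For $d\geq3$ the last admissible pair is the endpoint $(2,\frac{2d}{d-2})$. Burq, G\'erard and Tzvetkov~\cite{BGT} obtained it with a loss of $\frac12$ derivative on every compact manifold. On tori, decoupling and Sobolev embedding allow any loss larger than $\frac2{d+2}$. Quinn~\cite[Section~1]{Quinn} records the expectation that this can be improved, and we confirm it for the square torus.

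\begin{corollary}
\label{cor:endpoint}
Let $d\geq3$ and $\sigma>\frac{2-\kappa_d}{d+2-\kappa_d}$. For every $u_0\in H^\sigma(\T^d)$,
\[
\|u\|_{L^2_tL^{2d/(d-2)}_x}\lesssim_\sigma\|u_0\|_{H^\sigma}.
\]
\end{corollary}

A second consequence concerns the diagonal estimate itself. It says that a solution can nearly saturate that estimate on a set only if, at some single time, the set carries a large part of the mass.

\begin{corollary}
\label{cor:refined}
Let $d\geq2$ and $\vartheta=\frac{\kappa_d}{d+2}$. For every measurable $E\subset\T^{d+1}$, with time slices $E_t=\{x:(x,t)\in E\}$,
\[
\|u\|_{L^{2+4/d}(E)}\lesssim_\eps N^\eps\|u_0\|_2^{1-\vartheta}\sup_t\|u(\cdot,t)\|_{L^2(E_t)}^{\vartheta}.
\]
\end{corollary}

We now describe the proof. The diagonal estimate amounts to the bound $|E|^{2/(d+2)}$ for the proportion of the space-time mass of $u$ that a set $E$ can carry. The standard examples which attain this bound live on a small set of times. Our main task is to improve the exponent when every time slice of $E$ is small.

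To this end we relax the equation of the paraboloid to a congruence modulo an integer $n$ slightly larger than $|E|^{-2/(d+2)}$, and we run the Tomas--Stein argument on each coset of $(n^{-1}\Z/\Z)^{d+1}$. In Section~\ref{sec:reduction} we show that when $n$ is a random product of primes, we may assume that $E$ meets the cosets of various subgroups in few points. What remains is a matrix of Gauss sums indexed by about $n^{d/2}$ points, for whose norm we need a power saving over the trivial bound. We obtain it in Sections~\ref{sec:high} and~\ref{sec:all}. The key observation is that once the time variable is fixed modulo a divisor $q$ of $n$, a product of any number of Gauss sums modulo $q$ is a multiple of one of only $q^{d+1}$ functions. In a high tensor power of the matrix, all prime factors of $n$ but one can then be discarded at a cost which does not grow with the power.

Several ingredients have a history. The use of the divisor bound in a discrete Tomas--Stein argument is due to Bourgain~\cite{B93}. Projections onto the paraboloid modulo primes, and the device of averaging them before squaring, appear in the work of Wei~\cite{Wei}, who credits an argument of Lewko for the squares; this is the work closest to Section~\ref{sec:reduction}. Taking high moments of a bilinear sum in both variables goes back to Vinogradov and Karatsuba, and is familiar from the theory of two-source extractors~\cite{B05,Lewko}. Fixing a residue class to remove part of a modulus is the principle of the $q$-van der Corput method~\cite{GR}.

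The method has two further limitations. It is arithmetic, and it does not apply to irrational tori. It also gives nothing when $d=1$, since Section~\ref{sec:all} needs many points with a common time coordinate. We have made no effort to optimize the constant $10^{-8}$.

\section{Notation}
\label{sec:notation}

We write $e(x)=e^{2\pi ix}$ and $e_\ell(x)=e(x/\ell)$. The symbol $|E|$ denotes Lebesgue measure or, for a finite set, cardinality. For $x\in\F_\ell^d$ we put $|x|^2=x\cdot x$. Complex conjugation is denoted by $\calC$, and the norm of a matrix is its operator norm on $\ell^2$. Implied constants may depend on $d$. We set $\gamma=\frac2{d+2}$.

We assume that $N\geq2$. A quantity is \emph{polynomially bounded} if it is at most $N^C$. Here $C$ is a constant which may be increased a bounded number of times, and on which implied constants may depend. We write $X\lessapprox Y$ when $X\lesssim_\eps N^\eps Y+N^{-1/\eps}$ for every $\eps>0$. A \emph{wave} is a sum \eqref{eq:wave} with polynomially bounded frequencies and $\|u_0\|_2=1$.

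A subset of a torus is \emph{simple} if it is a union of polynomially many boxes, a box being a product of intervals. Polynomially many boxes cut the torus into polynomially many smaller boxes. Hence any set defined in terms of membership in polynomially many simple sets is again simple. A function is \emph{tame} if it is a sum of polynomially many terms $c\,e(\zeta\cdot z)1_\Omega(z)$, where $\Omega$ is a box and $|c|,|\zeta|$ are polynomially bounded. The part of a tame function with frequencies larger than $K$ has $L^2$ norm at most $N^{O(1)}K^{-1/2}$. When proving an $L^2$ bound of the form $X\lessapprox Y$, we may therefore truncate tame functions to polynomially bounded frequencies.

\section{Analytic preliminaries}
\label{sec:prelims}

In this section we collect the tools used later, and we reduce Theorem~\ref{thm:main} to a bound for the mass of a wave on a set with small time slices.

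The theorem of Bourgain and Demeter~\cite{BD} states that $\|u\|_{L^{2+4/d}(\T^{d+1})}\lessapprox1$ for every wave $u$. By H\"older's inequality,
\begin{equation}
\label{eq:BD}
\int_E|u|^2\lessapprox|E|^{\gamma}\qquad(E\subset\T^{d+1}).
\end{equation}

We use the divisor bound in the following form. Let $\omega:\Z^m\to\Z^{m'}$ be a fixed polynomial map. Let $\Pi_q$ be the projection of $L^2(\T^m)$ onto the frequencies $\zeta$ with $\omega(\zeta)\equiv0\bmod q$, and let $\Pi_0$ be the projection onto those with $\omega(\zeta)=0$.

\begin{lemma}
\label{lem:divisor}
Let $Q\geq1$ be polynomially bounded, and let $q$ be a random positive integer which takes each value with probability $\lessapprox Q^{-1}$. For tame functions $F$ and $F_q$,
\begin{align}
\label{eq:div1}
\E\|\Pi_qF\|_2^2&\lessapprox\|\Pi_0F\|_2^2+Q^{-1}\|F\|_2^2,\\
\label{eq:div2}
\|\E\,\Pi_qF_q\|_2^2&\lessapprox\E\|\Pi_0F_q\|_2^2+Q^{-1}\E\|\Pi_qF_q\|_2^2.
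\end{align}
\end{lemma}

\begin{proof}
If $\zeta$ is polynomially bounded and $\omega(\zeta)\neq0$, the divisor bound shows that $\mathbb{P}(q\mid\omega(\zeta))\lessapprox Q^{-1}$. This gives \eqref{eq:div1} by Plancherel. For \eqref{eq:div2} we use in addition the Cauchy--Schwarz inequality
\[
\big|\E\,1_{q\mid\omega(\zeta)}\wh{F}_q(\zeta)\big|^2\leq\mathbb{P}(q\mid\omega(\zeta))\cdot\E\,1_{q\mid\omega(\zeta)}|\wh{F}_q(\zeta)|^2.\qedhere
\]
\end{proof}

When $\omega(\xi,j)=j-|\xi|^2$ on $\Z^d\times\Z$, we write $P_q$ and $P_0$ for these projections. They fix every wave. Define the subgroups
\[
\Gamma_q=(q^{-1}\Z/\Z)^{d+1},\qquad\Gamma_q^x=(q^{-1}\Z/\Z)^d\times\{0\}
\]
of $\T^{d+1}$. If $n$ is odd and squarefree, each $z\in\Gamma_n$ is uniquely a sum $\sum_{\ell\mid n}z_\ell/\ell$ over the prime factors of $n$, with $z_\ell=(x_\ell,t_\ell)\in\F_\ell^d\times\F_\ell$. For $q\mid n$ we write $z_q,x_q,t_q$ for the tuples of components at the primes dividing $q$.

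By Fourier inversion, $P_nF=\sum_{z\in\Gamma_n}K_n(z)F(\cdot-z)$, where
\[
K_n(z)=\prod_{\ell\mid n}\ell^{-d-1}\sum_{\xi\in\F_\ell^d}e_\ell(\xi\cdot x_\ell+|\xi|^2t_\ell).
\]
On completing the square, the factor at $\ell$ becomes $\ell^{-1}(1_{z_\ell=0}+\ell^{-d/2}\phi_\ell(z_\ell))$. Here $\phi_\ell(x,0)=0$, and
\begin{equation}
\label{eq:phi}
\phi_\ell(x,t)=c_\ell(t)\,e_\ell\Big(-\frac{|x|^2}{4t}\Big),\qquad|c_\ell(t)|=1\qquad(t\neq0).
\end{equation}
Expanding the product, we obtain
\begin{equation}
\label{eq:kernel}
nK_n=\sum_{q\mid n}q^{-d/2}\Phi_q,\qquad\Phi_q(z)=1_{\Gamma_q}(z)\prod_{\ell\mid q}\phi_\ell(z_\ell).
\end{equation}

The next lemma is a reverse H\"older inequality in time. It rests on the Talbot effect: at a rational time, the propagator is a finite combination of translations.

\begin{lemma}
\label{lem:talbot}
Let $(s,p)$ be admissible, with $s<\infty$. For every wave $u$,
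\[
\|u\|_{L^s_tL^p_x}\lessapprox\|u\|_{L^1_tL^p_x}.
\]
\end{lemma}

\begin{proof}
Put $m(t)=\|u(\cdot,t)\|_p\geq1$. Let $q$ be an odd prime and $q\nmid j$. The multiplier $e_q(j|\xi|^2)$ acts as a combination of $q^d$ translations with coefficients of modulus $q^{-d/2}$. It has norm $1$ on $L^2$ and at most $q^{d/2}$ on $L^\infty$, hence at most $q^{d/2-d/p}=q^{2/s}$ on $L^p$. Therefore
\begin{equation}
\label{eq:talbot}
m(t+j/q)\geq q^{-2/s}m(t)\qquad(j\in\Z).
\end{equation}

Since $m$ has a polynomially bounded Lipschitz constant, there is a step function $m'$, on polynomially many equal intervals, with $|m-m'|\leq1$. Let $\lambda\geq2$, and suppose that $\calT=\{m'>\lambda\}$ is not empty. Put $Q=2|\calT|^{-1/2}$, let $q$ be a uniformly random prime in $(Q,2Q]$, and set
\[
h(t)=\E\,\frac1q\sum_{j\bmod q}1_\calT(t-j/q).
\]
Then $\int h=|\calT|$. Both parts of Lemma~\ref{lem:divisor}, with $\omega(j)=j$, give
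\[
\|h\|_2^2\lessapprox|\calT|^2+Q^{-2}|\calT|\lesssim|\calT|^2.
\]
By Cauchy--Schwarz, $1\lessapprox|\{h>0\}|$. On the set $\{h>0\}$ we have $m\gtrsim\lambda Q^{-2/s}$ by \eqref{eq:talbot}, so that $\lambda|\calT|^{1/s}\lessapprox\|m\|_1$. It remains to sum over the $O(\log N)$ relevant dyadic values of $\lambda$.
\end{proof}

\begin{lemma}
\label{lem:sets}
Let $d\geq2$ and $D>d$. Suppose that
\begin{equation}
\label{eq:sets}
\int_E|u|^2\lessapprox\mu^{2/D}
\end{equation}
for all waves $u$, all $\mu\in(0,1]$ and all simple sets $E$ with $\sup_t|E_t|\leq\mu$. Then \eqref{eq:conj} holds for all $s\geq2D/d$ and $p\geq2$.
\end{lemma}

\begin{proof}
Let $p=\frac{2D}{D-2}$, so that $(2D/d,p)$ is admissible and $1-\frac2p=\frac2D$. Given a wave $u$, choose a step function $u'$, on a grid of polynomially many equal cubes, with $|u-u'|\leq1$. For dyadic $\lambda\geq2$ and $\mu\leq1$, let $E$ be the union of those time slices of $\{\lambda<|u'|\leq2\lambda\}$ whose measure lies in $(\mu/2,\mu]$. This set is simple, and
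\[
\|u1_E\|_{L^2_tL^p_x}^2\lesssim\lambda^2\mu^{\frac2p-1}|E|\lesssim\mu^{-2/D}\int_E|u|^2\lessapprox1.
\]
Only $O(\log^2N)$ of these sets are nonempty, and $|u|\leq3$ outside their union. Hence $\|u\|_{L^2_tL^p_x}\lessapprox1$, and Lemma~\ref{lem:talbot} raises the time exponent to $2D/d$. Interpolation with $\|u\|_{L^\infty_tL^2_x}=1$ gives the admissible pairs with larger $s$. The inequalities of H\"older and Bernstein in $x$ give the remaining pairs.
\end{proof}

\section{Reduction to finite groups}
\label{sec:reduction}

In this section we derive \eqref{eq:sets} from a statement about subsets of $\Gamma_n$, and we deduce the results of the introduction.

A \emph{type} is a tuple $(\theta_1,\dots,\theta_L)$ of positive numbers with sum $2$. Given a large parameter $Q$, a \emph{modulus} of this type is a product $n=\ell_1\cdots\ell_L$ of primes with
\[
\ell_i\equiv3\bmod4,\qquad2^iQ^{\theta_i}<\ell_i\leq2^{i+1}Q^{\theta_i}.
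\]
The primes are distinct when $Q$ is large, and $n\asymp Q^2$. We call a set $I\subset\{1,\dots,L\}$, and the corresponding divisor $\prod_{i\in I}\ell_i$, \emph{small} if $\sum_{i\in I}\theta_i\leq1$. A set $A\subset\T^{d+1}$ is \emph{$B$-sparse} if, for all coprime small divisors $q,q'$ of $n$ and all $z\in\T^{d+1}$,
\begin{align}
\label{eq:sparse1}
|A\cap(z+\Gamma_q+\Gamma_{q'})|&\leq B(q')^d,\\
\label{eq:sparse2}
|A\cap(z+\Gamma_q+\Gamma^x_{q'})|&\leq B(q')^{d-1}.
\end{align}
The divisor $q'=1$ is allowed, so a coset of $\Gamma_q$ contains at most $B$ points of $A$.

We say that $\kappa\in(0,1]$ is \emph{attainable} if there is a type with the following property. For all large $Q$, every modulus $n$ and every $Q^\kappa$-sparse set $A\subset\Gamma_n$,
\begin{gather}
\label{eq:att1}
\max_z|A\cap(z+\Gamma_q)|\lesssim q^{d/2}\qquad(q\mid n,\ 1<q<n),\\
\label{eq:att2}
\big\|(\Phi_n(y-z))_{y,z\in A}\big\|\lesssim Q^d.
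\end{gather}
For the types that we use, the trivial bound in \eqref{eq:att2} is $|A|\lesssim Q^{d+\kappa}$.

\begin{proposition}
\label{prop:reduction}
Let $d\geq2$. If $\kappa$ is attainable, then \eqref{eq:sets} holds with $D=d+2-\kappa$.
\end{proposition}

We first explain how the main results follow.

\begin{proof}[Proof of Theorem~\ref{thm:main} and of Corollaries~\ref{cor:endpoint} and~\ref{cor:refined}]
The number $\kappa_d$ is attainable by Propositions~\ref{prop:high} and~\ref{prop:all} below. Theorem~\ref{thm:main} then follows from Proposition~\ref{prop:reduction} and Lemma~\ref{lem:sets}.

Let $D=d+2-\kappa_d$ and $(s,p)=(\frac{2D}d,\frac{2D}{D-2})$. Bernstein's inequality from $L^p$ to $L^{2d/(d-2)}$ costs a factor $N^{(D-d)/D}$, and summing over dyadic $N$ gives Corollary~\ref{cor:endpoint}. Corollary~\ref{cor:refined} follows from H\"older's inequality
$\|F\|_{2+4/d}\leq\|F\|_{L^s_tL^p_x}^{1-\vartheta}\|F\|_{L^\infty_tL^2_x}^{\vartheta}$
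with $F=u1_E$.
\end{proof}

We turn to the proof of Proposition~\ref{prop:reduction}. Fix a type for which $\kappa$ is attained and a number $0<\delta\leq\kappa/2$; implied constants may depend on both. Given $\mu$, define $Q$, $B$ and $\Delta$ by
\begin{equation}
\label{eq:params}
B=Q^\kappa,\qquad\Delta=Q^\delta,\qquad\mu=Q^{-D-2\delta}=B\Delta^{-2}Q^{-d-2}.
\end{equation}
Since $D\geq3$, the bound \eqref{eq:sets} is trivial when $\mu\leq\|u\|_\infty^{-6}$. It is also trivial when $Q$ is bounded. We may thus assume that $Q$ is large and polynomially bounded.

Choose the primes $\ell_i$ independently and uniformly at random. For a small set $I$, the divisor $q=\prod_{i\in I}\ell_i$ has size comparable to $Q_I=\prod_{i\in I}Q^{\theta_i}\leq Q$. By the prime number theorem modulo $4$, it takes each value with probability $\lessapprox Q_I^{-1}$.

Let $E$ be a simple set with $\sup_t|E_t|\leq\mu$. We define
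\[
Z_q=\{z\in\T^{d+1}:|E\cap(z+\Gamma_q)|>B/\Delta\}.
\]
This set is invariant under $\Gamma_q$, and $Z_1$ is empty. We first dispose of the points which lie in many of the sets $Z_q$.

\begin{lemma}
\label{lem:heavy}
Suppose that $\int_E|v|^2\lessapprox\eta$ for all waves $v$. Let $I$ be small, let $q$ be the corresponding divisor, and put $W_I=\{z\in E:\mathbb{P}(z\in Z_q)\geq2^{-L-1}\}$. For every wave $u$,
\[
\int_{W_I}|u|^2\lessapprox\Delta^{-\gamma}\eta+Q^{-2}.
\]
\end{lemma}

\begin{proof}
Markov's inequality and \eqref{eq:params} give $|Z_q|\leq q^{d+1}\mu\Delta/B=q^{d+1}Q^{-d-2}\Delta^{-1}$. The union $Z$ of the sets $Z_q$, over all possible values of $q$, therefore satisfies $|Z|\lesssim(Q_I/Q)^{d+2}\Delta^{-1}$. By \eqref{eq:BD},
\begin{equation}
\label{eq:massZ}
\int_Z|u|^2\lessapprox(Q_I/Q)^2\Delta^{-\gamma}.
\end{equation}

Put $g=u1_{W_I}$, $g_q=g1_{Z_q}$ and $h=\E\,P_qg_q$. As $P_q$ is a combination of translations by elements of $\Gamma_q$, we have $P_qg_q=1_{Z_q}P_qg$. Thus $h$ is supported on $Z$, and $\|P_qg_q\|_2\leq\|P_qg\|_2$. Since $P_qu=u$,
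\begin{equation}
\label{eq:pairing}
\langle u,h\rangle=\E\int_{W_I\cap Z_q}|u|^2\gtrsim\|g\|_2^2.
\end{equation}
By duality, the hypothesis implies that $\|P_0F\|_2^2\lessapprox\eta\|F\|_2^2$ for tame $F$ supported on $E$. Lemma~\ref{lem:divisor} now yields
\[
\|h\|_2^2\lessapprox\eta\|g\|_2^2+Q_I^{-1}\E\|P_qg\|_2^2\lessapprox(\eta+Q_I^{-2})\|g\|_2^2.
\]
Applying Cauchy--Schwarz in \eqref{eq:pairing} and inserting \eqref{eq:massZ}, we conclude that
$\|g\|_2^2\lessapprox(Q_I/Q)^2\Delta^{-\gamma}(\eta+Q_I^{-2})$.
\end{proof}

The next lemma is the only place where the time slices of $E$, and not just its measure, need to be small.

\begin{lemma}
\label{lem:sparse}
There is a simple set $E'\subset E$, depending on $n$, such that $\E|E'|\lessapprox|E|/\Delta$ and the set
\[
E^*=E\smallsetminus\Big(E'\cup\bigcup_{q\mid n\ \mathrm{small}}Z_q\Big)
\]
is $B$-sparse.
\end{lemma}

\begin{proof}
The conditions with $q'=1$ hold because $Z_q$ has been removed. Consider disjoint small sets $I$ and $I'\neq\varnothing$, with divisors $q$ and $q'$. Let $H$ be $\Gamma_{q'}$ or $\Gamma_{q'}^x$, and put
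\[
F=\sum_{w\in\Gamma_q}1_{E\smallsetminus Z_q}(\cdot+w),\qquad\nu=\sum_{w\in H}F(\cdot+w).
\]
Then $\nu(z)$ counts the points of $E\smallsetminus Z_q$ in $z+\Gamma_q+H$. We have $\nu=|H|\Pi_{q'}F$, where $\omega(\xi,j)$ is $(\xi,j)$ in the first case and $\xi$ in the second. As $\nu$ is invariant under $\Gamma_q$,
\[
\int_{E\smallsetminus Z_q}\nu=q^{-d-1}\int F\nu=q^{-d-1}|H|\,\|\Pi_{q'}F\|_2^2.
\]
We know that $0\leq F\leq B/\Delta$ and $\int F\leq q^{d+1}|E|$. Moreover, for every $t$,
\[
\int_{\T^d}F(x,t)\,dx\leq q^{d+1}\mu\lesssim\frac B{\Delta Q}.
\]
In both cases it follows that $\|\Pi_0F\|_2^2\lesssim B(\Delta Q)^{-1}\int F$. We fix $q$ and average over $q'$ by means of \eqref{eq:div1}. This gives $\E\|\Pi_{q'}F\|_2^2\lessapprox B(\Delta Q_{I'})^{-1}\int F$, and therefore
\[
\E\int_{E\smallsetminus Z_q}\frac{q'\nu}{B|H|}\lessapprox\frac{|E|}\Delta.
\]
Let $E'$ be the union, over the $O(1)$ choices of $I$, $I'$ and $H$, of the sets of points of $E\smallsetminus Z_q$ at which $\nu>B|H|/q'$. Its expected measure is $\lessapprox|E|/\Delta$ by Markov's inequality. Any coset of $\Gamma_q+H$ which meets $E^*$ contains at most $B|H|/q'$ points of $E^*$, as required.
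\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
We show by induction on $j\geq0$ that
\begin{equation}
\label{eq:induction}
\int_E|u|^2\lessapprox Q^{-2}+(\Delta^{-j}|E|)^\gamma
\end{equation}
for all waves $u$ and all simple sets $E$ with $\sup_t|E_t|\leq\mu$. The case $j=0$ follows from \eqref{eq:BD}. Assume \eqref{eq:induction} for some $j$.

Let $W$ be the union of the sets $W_I$ of Lemma~\ref{lem:heavy}. A point of $E\smallsetminus W$ lies in $E'\cup E^*$ with probability at least $\frac12$, so
\[
\int_E|u|^2\leq\int_W|u|^2+2\,\E\int_{E'}|u|^2+2\,\E\int_{E^*}|u|^2.
\]
The first term is $\lessapprox Q^{-2}+(\Delta^{-j-1}|E|)^\gamma$ by Lemma~\ref{lem:heavy}. The same holds for the second, by the inductive hypothesis for $E'$, Jensen's inequality and Lemma~\ref{lem:sparse}.

For the third term, note that
\[
\int_{E^*}|u|^2=\|1_{E^*}P_nu\|_2^2\leq\|1_{E^*}P_n1_{E^*}\|_{L^2\to L^2}.
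\]
The last operator acts on each coset of $\Gamma_n$ separately, by the matrix $(K_n(y-z))_{y,z\in A}$ of some $B$-sparse set $A\subset\Gamma_n$. We expand this matrix using \eqref{eq:kernel}. The term $q=1$ is the identity. The terms with $1<q<n$ have norm $O(1)$ by Schur's test and \eqref{eq:att1}, and so does the term $q=n$ by \eqref{eq:att2}. Thus the third term is $O(1/n)=O(Q^{-2})$, which completes the induction.

Taking $j\geq(d+2)/\delta$, we obtain $\int_E|u|^2\lessapprox Q^{-2}=\mu^{2/(D+2\delta)}$. Since $1/\mu$ is polynomially bounded and $\delta$ is arbitrarily small, \eqref{eq:sets} follows.
\end{proof}

\section{Matrices of Gauss sums in high dimension}
\label{sec:high}

In this section we treat the dimensions $d\geq10$, where a fourth moment suffices. The argument also shows in a simple setting the effect of fixing the time modulo a divisor of $n$.

\begin{proposition}
\label{prop:high}
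For $d\geq10$, the number $\kappa=\frac{d-9}{2d+5}$ is attainable.
\end{proposition}

\begin{proof}
We use the type $(2\kappa,1-2\kappa,1)$. Writing $B=Q^\kappa$, we have $n=abr$ with primes
\[
a\asymp B^2,\qquad b\asymp Q/B^2=Q^{23/(2d+5)},\qquad r\asymp Q.
\]
Let $A\subset\Gamma_n$ be $B$-sparse, and put $M=BQ^d$. Then $|A|\lesssim M$, and by \eqref{eq:sparse2} each value of $t_r$ is taken $O(M/Q)$ times on $A$.

By \eqref{eq:sparse1}, a coset of $\Gamma_q$ contains at most $B$ points of $A$ if $q\in\{a,b,ab,r\}$, at most $Ba^d$ if $q=ar$, and at most $Bb^d$ if $q=br$. Since $B\lesssim\min(a,b)^{d/2}$, this proves \eqref{eq:att1}.

For \eqref{eq:att2} we must show that the matrix
\[
S(z,z')=\sum_{y\in A}\overline{\Phi_n(y-z)}\,\Phi_n(y-z')\qquad(z,z'\in A)
\]
has norm $O(Q^{2d})$. Write $z=(x,t)$ and $z'=(x',t')$. By Schur's test, the entries with $t_r=t'_r$ contribute $O(M^2/Q)=O(Q^{2d})$. We bound the rest of the matrix in Hilbert--Schmidt norm, and from now on sums over $z,z'$ are restricted to $t_r\neq t_r'$.

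Let $A_\tau$ be the set of points of $A$ with time $\tau$, and let $S_\tau(z,z')$ be the contribution of $y\in A_\tau$. Write $\tau\sim\tau'$ when $\tau_b=\tau'_b$ and $\tau_r\neq\tau'_r$, and put
\[
V=\sum_\tau|S_\tau|,\qquad V'=\sum_{\tau\sim\tau'}|S_\tau S_{\tau'}|.
\]
By Cauchy--Schwarz over the values of $\tau_b$,
\[
V^2\leq b\sum_{\tau_b=\tau'_b}|S_\tau S_{\tau'}|\lesssim\frac{bM}QV+bV'.
\]
Hence $|S|^2\leq V^2\lesssim(bM/Q)^2+bV'$, and
\begin{equation}
\label{eq:HS}
\sum_{z,z'}|S|^2\lesssim Q^{4d}+b\sum_{z,z'}V'.
\end{equation}

Fix $t,t'$ and $\tau\sim\tau'$. We compute in the ring $\F_a\times\F_b\times\F_r$. We may assume that the four differences between $\tau,\tau'$ and $t,t'$ are units, since otherwise $S_\tau S_{\tau'}=0$. By \eqref{eq:phi},
\[
|S_\tau(z,z')|=|\wh{g}(\xi)|,\qquad\xi=\frac{x'}{2(\tau-t')}-\frac x{2(\tau-t)},
\]
where $g$ is a unimodular function on $A_\tau$ which does not depend on $x,x'$, and $\wh g(\xi)=\sum_{(v,\tau)\in A_\tau}g(v)\prod_{\ell\mid n}e_\ell(\xi_\ell\cdot v_\ell)$. In the same way $|S_{\tau'}|=|\wh{g'}(\xi')|$.

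We have $\xi_b=\xi'_b$. Modulo $r$, the map $(x,x')\mapsto(\xi,\xi')$ is given, up to nonzero scalars, by a $2\times2$ Cauchy matrix, so it is invertible. Each value of $z_r$ is taken at most $B$ times on $A$, and therefore each pair $(\xi,\xi')$ arises from at most $B^2$ pairs $(z,z')$. By Plancherel, $\sum_\xi|\wh g(\xi)|^2=n^d|A_\tau|$. For a fixed value of $\xi'_b$, Plancherel modulo $ar$ gives $\sum|\wh{g'}(\xi')|^2\leq(n/b)^dB|A_{\tau'}|$, because a coset of $\Gamma_b$ contains at most $B$ points of $A$. Thus
\[
\sum_{z\in A_t,\ z'\in A_{t'}}|S_\tau S_{\tau'}|^2\leq B^3n^{2d}b^{-d}|A_\tau||A_{\tau'}|.
\]
We sum this over $t,t',\tau,\tau'$. There are $O(M^2n^2/b)$ quadruples $(z,z',\tau,\tau')$ with $\tau\sim\tau'$, so Cauchy--Schwarz gives
\[
b\sum_{z,z'}V'\lesssim b\,\big(M^2n^2b^{-1}\big)^{1/2}\big(B^3n^{2d+2}b^{-d}M^2\big)^{1/2}\asymp Q^{4d+4}B^{7/2}b^{-(d-1)/2}.
\]
Our value of $\kappa$ satisfies $8+7\kappa=(1-2\kappa)(d-1)$. The right-hand side is therefore $O(Q^{4d})$, and \eqref{eq:HS} finishes the proof.
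\end{proof}

\section{Matrices of Gauss sums in arbitrary dimension}
\label{sec:all}

In this section we prove the following result, which covers the remaining cases of Theorem~\ref{thm:main}.

\begin{proposition}
\label{prop:all}
For $d\geq2$, the number $\kappa=10^{-8}$ is attainable.
\end{proposition}

Put $R=Q^{1/12}$. We use moduli with fifteen prime factors,
\[
n=abc\rho,\qquad\rho=r_1\cdots r_{12},\qquad a\asymp R^{3/4},\quad b\asymp R^{1/4},\quad c\asymp R^{11},\quad r_i\asymp R.
\]
Both $abc$ and $\rho$ are small divisors of size comparable to $Q$. We put $B=Q^\kappa$ and $M=BQ^d$, and we fix a $B$-sparse set $A\subset\Gamma_n$. By \eqref{eq:sparse1} we have $|A|\lesssim M$.

\subsection{The proper divisors}
\label{sec:proper}

Let $q\mid n$ with $1<q<n$. We claim that $q=q_1q_2$, with $q_1,q_2$ small and $q_2\lesssim q_1R^{-1/4}$. The two factors $(q,abc)$ and $(q,\rho)$ are small, and each is comparable to an integer power of $R^{1/4}$. If these powers differ, the claim holds. Otherwise both factors are comparable to $R^i$ with an integer $1\leq i\leq11$, and we move one prime from the second factor to the first.

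By \eqref{eq:sparse1}, a coset of $\Gamma_q$ then contains at most $Bq_2^d\lesssim BR^{-d/8}q^{d/2}\leq q^{d/2}$ points of $A$. This proves \eqref{eq:att1}.

\subsection{Decomposition into blocks}

Let $h=\lceil R^{d-13/12}\rceil$. For a prime $r\mid\rho$, an \emph{$r$-packet} is a set of $h$ points of $A$ which have the same value of $t_{a\rho}$ and distinct values of $x_r$.

\begin{lemma}
\label{lem:packets}
There is a partition $A=A_0\cup A_1\cup\dots\cup A_{12}$ such that $|A_0|\lesssim MR^{-1/4}$ and each $A_i$ with $i\geq1$ is a disjoint union of $r_i$-packets.
\end{lemma}

\begin{proof}
Remove packets from $A$ one at a time, and let $A_0$ be what is left when no packet remains. Among the points of $A_0$ with a given $t_{a\rho}$, each $x_{r_i}$ takes fewer than $h$ values, so $z_\rho$ takes fewer than $h^{12}$ values. A value of $z_\rho$ defines a coset of $\Gamma_{abc}$, which contains at most $B$ points of $A$. Hence $|A_0|\leq a\rho h^{12}B\lesssim BR^{12d-1/4}$.
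\end{proof}

Fix $i\geq1$ and write
\[
r=r_i,\qquad q=a\rho/r\asymp QR^{-1/4},\qquad q'=bc\asymp QR^{-3/4},
\]
so that $n=qq'r$. Put $M_1=M/q$ and $M_2=M/q'$; both exceed $h$. We partition $A_i$ into $O(q)$ sets $X$, each a union of packets on which $t_q$ is constant, with $|X|\leq M_1$. We also partition $A$ into $O(q')$ sets $Y$ on which $t_{q'}$ is constant, with $|Y|\leq M_2$. These sets have the following properties.
\begin{enumerate}
\item[(a)] Each value of $t_r$ is taken $O(M_1R^{-1/4})$ times on $X$.
\item[(b)] Each value of $t_r$ is taken $O(M_2R^{-3/4})$ times on $Y$.
\item[(c)] Each value of $z_r$ is taken $O(M_2R^{1/4-d})$ times on $Y$.
\end{enumerate}
Indeed, the points in question lie in a single coset of
\[
\Gamma_{abc}+\Gamma^x_\rho,\qquad\Gamma_{ab\rho/r}+\Gamma^x_{cr},\qquad\Gamma_{ab\rho/r}+\Gamma^x_c,
\]
respectively. By \eqref{eq:sparse2}, their number is $O(M/Q)$ in the first two cases and $O(R^{1-d}M/Q)$ in the third.

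\subsection{The norm of a block}

\begin{proposition}
\label{prop:block}
For $X$ and $Y$ as above, the matrix $\Phi=(\Phi_n(y-z))_{y\in Y,\,z\in X}$ satisfies
\[
\|\Phi\|^2\lesssim M_1M_2R^{-1/1200000}.
\]
\end{proposition}

Let $k=600$ and $J=5k$. For $\bfy\in Y^k$, $\bfz\in X^J$ and a divisor $m$ of $n$, define
\[
\Psi_m(\bfy,\bfz)=\prod_{\ell\mid m}\ \prod_{i=1}^k\ \prod_{j=1}^J\calC^j\phi_\ell\big((y_i-z_j)_\ell\big).
\]
Let $\calY\subset Y^k$ and $\calX\subset X^J$ be the sets of tuples whose entries have pairwise distinct values of $t_r$, and put $T(\bfz)=\sum_{\bfy\in\calY}\Psi_n(\bfy,\bfz)$. The first lemma removes all primes other than $r$, at a cost which does not depend on $k$ or $J$.

\begin{lemma}
\label{lem:remove}
We have
\[
\sum_{\bfz\in\calX}|T(\bfz)|^2\leq(qq')^{d+1}\sum_{\bfy,\bfy'\in\calY}\Big|\sum_{\bfz\in\calX}\Psi_r(\bfy,\bfz)\overline{\Psi_r(\bfy',\bfz)}\Big|.
\]
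\end{lemma}

\begin{proof}
Let $\ell\mid q'$. For $y\in Y$ we can write $y_\ell=(v,\tau)$ with $\tau$ independent of $y$. By \eqref{eq:phi},
\[
\prod_{j=1}^J\calC^j\phi_\ell\big((y-z_j)_\ell\big)=\alpha\,e_\ell(\beta|v|^2+\xi\cdot v),
\]
where $|\alpha|\leq1$, and where $\alpha$ and $(\beta,\xi)\in\F_\ell^{d+1}$ depend only on $\bfz$. We sort the tuples $\bfz$ by the values of $(\beta,\xi)$ at all primes $\ell\mid q'$. This splits $\calX$ into at most $(q')^{d+1}$ classes. For $\bfz$ in one class, $\Psi_{q'}$ is a function of $\bfy$ times a function of $\bfz$, both bounded by $1$.

Since $t_q$ is constant on $X$, the same argument splits $\calY$ into at most $q^{d+1}$ classes on which $\Psi_q$ factors in this way. For each pair of classes $\calX',\calY'$ we thus have $\Psi_n=\alpha(\bfy)\alpha'(\bfz)\Psi_r$ on $\calY'\times\calX'$, where $\alpha,\alpha'$ depend on the pair and are bounded by $1$. By Cauchy--Schwarz,
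\[
\sum_{\bfz\in\calX}|T(\bfz)|^2\leq q^{d+1}\sum_{\calX',\calY'}\ \sum_{\bfz\in\calX'}\Big|\sum_{\bfy\in\calY'}\alpha(\bfy)\Psi_r(\bfy,\bfz)\Big|^2.
\]
We extend the sum over $\bfz$ from $\calX'$ to $\calX$, expand the square, and use the triangle inequality.
\end{proof}

The second lemma shows that the prime $r$ alone gives a saving which is exponential in $k$.

\begin{lemma}
\label{lem:oneprime}
For every $\bfy'\in\calY$,
\[
\sum_{\bfy\in\calY}\Big|\sum_{\bfz\in\calX}\Psi_r(\bfy,\bfz)\overline{\Psi_r(\bfy',\bfz)}\Big|\lesssim M_1^J\big(M_2R^{-d/16}\big)^k.
\]
\end{lemma}

\begin{proof}
The set $\calX$ is a disjoint union of at most $(M_1/h)^J$ products $\pi_1\times\dots\times\pi_J$ of packets whose times modulo $r$, say $s_1,\dots,s_J$, are distinct. Fix such a product. Put $w(z)=\prod_{i}\overline{\phi_r((y_i'-z)_r)}$, and define
\[
G_j(\beta,\xi)=\frac1h\Big|\sum_{z\in\pi_j}w(z)\,e_r\Big(\frac{\beta|x_r|^2-2\xi\cdot x_r}4\Big)\Big|\leq1\qquad\big((\beta,\xi)\in\F_r^{d+1}\big).
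\]
The points of a packet have distinct values of $x_r$. For $d\geq3$ we use Plancherel, which gives
$\sum G_j^4\leq\sum G_j^2\leq r^{d+1}/h\lesssim R^{25/12}$.
For $d=2$ we use Lemma~\ref{lem:energy}, which gives
$\sum G_j^4\lesssim r^3h^{-3/2}\lesssim R^{13/8}$.
In both cases,
\begin{equation}
\label{eq:fourth}
R^{1/4-d}\sum_{\beta,\xi}G_j(\beta,\xi)^4\lesssim R^{-d/16}.
\end{equation}

For $\bfy\in\calY$, write $(y_i)_r=(v_i,\tau_i)$ and
\[
\Lambda_\bfy(s)=\sum_{i=1}^k\frac{(1,v_i)}{s-\tau_i}\in\F_r^{d+1}.
\]
The sum over $\bfz\in\pi_1\times\dots\times\pi_J$ vanishes if some $\tau_i$ equals some $s_j$, and we discard such $\bfy$. For the others, the sum factors by \eqref{eq:phi}, and its modulus is $h^J\prod_jG_j(\Lambda_\bfy(s_j))$.

Since $J=5k$, four applications of Lemma~\ref{lem:rational} produce four disjoint sets $I\subset\{1,\dots,J\}$ of size $k$, for each of which $\{s_j:j\in I\}$ determines the tuple $((v_i,\tau_i))_i$. As $G_j\leq1$, and a product of four numbers is at most the largest of their fourth powers,
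\[
\prod_{j=1}^JG_j(\Lambda_\bfy(s_j))\leq\sum_I\ \prod_{j\in I}G_j(\Lambda_\bfy(s_j))^4,
\]
where $I$ runs over all sets of size $k$ which determine that tuple.

There are $O(1)$ possible sets $I$. Fix one, and consider the tuples $\bfy$ for which it occurs. By the definition of a determining set and property (c), the map $\bfy\mapsto(\Lambda_\bfy(s_j))_{j\in I}$ takes each value $O((M_2R^{1/4-d})^k)$ times on these tuples. By \eqref{eq:fourth}, it follows that
\[
\sum_{\bfy}\prod_{j=1}^JG_j(\Lambda_\bfy(s_j))\lesssim\big(M_2R^{-d/16}\big)^k.
\]
We conclude by multiplying by $h^J$ and summing over the products of packets.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:block}]
For $\bfz\in X^J$ put $S(\bfz)=\sum_{y\in Y}\prod_j\calC^j\Phi_n(y-z_j)$. Let $f\in\ell^2(X)$ have norm $1$. Since $J$ is even, H\"older's inequality and Cauchy--Schwarz give
\[
\|\Phi f\|_2^J\leq M_2^{J/2-1}\sum_{\bfz\in X^J}S(\bfz)\prod_{j=1}^J\calC^jf(z_j)\leq M_2^{J/2-1}\Big(\sum_{\bfz\in X^J}|S(\bfz)|^2\Big)^{1/2}.
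\]
We have $|S|\leq M_2$, and $|X^J\smallsetminus\calX|\lesssim M_1^JR^{-1/4}$ by (a). Therefore
\begin{equation}
\label{eq:tensor}
\Big(\frac{\|\Phi\|^2}{M_1M_2}\Big)^J\lesssim R^{-1/4}+M_1^{-J}\sum_{\bfz\in\calX}\Big|\frac{S(\bfz)}{M_2}\Big|^2.
\end{equation}

Expanding the $k$-th power and using (b), we find that $S(\bfz)^k=T(\bfz)+O(M_2^kR^{-3/4})$. Since $qq'\asymp R^{23}$, Lemmas~\ref{lem:remove} and~\ref{lem:oneprime} show that
\[
M_1^{-J}\sum_{\bfz\in\calX}|T(\bfz)|^2\lesssim M_2^{2k}R^{23(d+1)-600d/16}\leq M_2^{2k}R^{-6}.
\]
Hence $M_1^{-J}\sum_{\calX}|S/M_2|^{2k}\lesssim R^{-3/2}$. By H\"older's inequality, the right-hand side of \eqref{eq:tensor} is $O(R^{-1/400})$. The result follows as $J=3000$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:all}]
We proved \eqref{eq:att1} in Section~\ref{sec:proper}. For \eqref{eq:att2}, we split the columns of the matrix according to Lemma~\ref{lem:packets}. The columns in $A_0$ form a matrix of norm at most $(|A||A_0|)^{1/2}\lesssim MR^{-1/8}$. For $i\geq1$, the columns in $A_i$ form a matrix with $O(qq')$ blocks. Its squared norm is at most the sum of the squared norms of the blocks, which is $O(M^2R^{-1/1200000})$ by Proposition~\ref{prop:block}. Altogether,
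\[
\big\|(\Phi_n(y-z))_{y,z\in A}\big\|\lesssim Q^{d+\kappa-1/28800000}\leq Q^d.\qedhere
\]
\end{proof}

\appendix
\section{Two lemmas over finite fields}

The first lemma is the standard bound for the additive energy of a subset of the anisotropic paraboloid, due to Mockenhaupt and Tao~\cite{MT}. We recall its proof.

\begin{lemma}
\label{lem:energy}
Let $r\equiv3\bmod4$ be prime, let $U\subset\F_r^2$, and let $|w|\leq1$ on $U$. Then
\[
\sum_{(\beta,\xi)\in\F_r^3}\Big|\sum_{x\in U}w(x)e_r(\beta|x|^2+\xi\cdot x)\Big|^4\lesssim r^3|U|^{5/2}.
\]
\end{lemma}

\begin{proof}
By orthogonality, the sum is at most $r^3$ times the number of solutions in $U$ of $x_1+x_2=x_3+x_4$ and $|x_1|^2+|x_2|^2=|x_3|^2+|x_4|^2$. Eliminating $x_4$ gives $(x_1-x_3)\cdot(x_2-x_3)=0$. There are $|U|^2$ solutions with $x_3=x_1$.

Fix $x_1$. Each $x_3\neq x_1$ confines $x_2$ to a line through $x_3$. If $x_3$ and $x_3'$ give the same line, then $v=x_3-x_3'$ is orthogonal to both $x_1-x_3$ and $x_1-x_3'$. Thus $|v|^2=0$, and $v=0$ because $-1$ is not a square. We are therefore counting incidences between $|U|$ points and at most $|U|$ distinct lines. By Cauchy--Schwarz there are $O(|U|^{3/2})$ of them.
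\end{proof}

The second lemma concerns interpolation by rational functions. Let $r>k$ be prime. We consider tuples $\bfy=((v_i,\tau_i))_{i\leq k}$ of points of $\F_r^d\times\F_r$ with distinct $\tau_i$, which we call the poles of $\bfy$, and we put $\Lambda_\bfy(s)=\sum_i(1,v_i)/(s-\tau_i)$. A set $\Sigma\subset\F_r$ which avoids the poles of $\bfy$ \emph{determines} $\bfy$ if the following holds: every tuple $\tilde\bfy$ with poles outside $\Sigma$ and with $\Lambda_{\tilde\bfy}=\Lambda_\bfy$ on $\Sigma$ is a permutation of $\bfy$.

\begin{lemma}
\label{lem:rational}
Any set of $2k-1$ elements of $\F_r$ which avoids the poles of $\bfy$ has a subset of size $k$ which determines $\bfy$.
\end{lemma}

\begin{proof}
Let $f(s)=\prod_i(s-\tau_i)$. If $g\neq0$ is a polynomial of degree less than $k$, then $g'f-gf'$ has degree exactly $\deg g+k-1\leq2k-2$, because $\deg g-k\neq0$ in $\F_r$. Hence the $2k-1$ linear forms $g\mapsto(g'f-gf')(s)$ span the dual of the space of polynomials of degree less than $k$. Choose a set $\Sigma$ of $k$ points for which they form a basis.

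Suppose that $\Lambda_{\tilde\bfy}=\Lambda_\bfy$ on $\Sigma$, and define $\tilde f$ from $\tilde\bfy$ in the same way. The first coordinate gives $\tilde f'/\tilde f=f'/f$ on $\Sigma$. Thus $g=\tilde f-f$ has degree less than $k$, and $g'f-gf'$ vanishes on $\Sigma$. It follows that $\tilde f=f$, and after a permutation $\tilde\tau_i=\tau_i$ for all $i$. Each coordinate of $f(s)\sum_i(\tilde v_i-v_i)/(s-\tau_i)$ is now a polynomial of degree less than $k$ with $k$ zeros. It vanishes identically, and evaluating at $\tau_i$ gives $\tilde v_i=v_i$.
\end{proof}

\end{document}
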